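\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inte}{\operatorname{int}}

\title{Path-Complete Graphs and the\\ Boundary of Uniform Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use path-complete graph Lyapunov functions to study the set of uniformly hyperbolic tuples of matrices in $\SL$. We prove that, over any transitive subshift of finite type, almost every tuple either is uniformly hyperbolic or has an elliptic periodic product. This establishes the almost everywhere form of a dichotomy proposed by Yoccoz, which is known to fail pointwise. We then answer in the negative two questions of Avila, Bochi, and Yoccoz. For three or more matrices, an analytic curve can meet the boundary of the hyperbolicity locus in a set with uncountably many components, and some boundary points lie in the closure of no component of the locus. For three matrices these points form a set of full Hausdorff dimension. As an application, we show that almost every energy in the spectrum of a Schr\"odinger operator generated by a subshift of finite type lies in a band of a periodic operator.
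\end{abstract}

\section{Introduction}
Let $\cA=(A_1,\ldots,A_N)$ be a tuple of matrices in $\SL$, and let $\Sigma\subseteq\{1,\ldots,N\}^{\Z}$ be a transitive subshift of finite type, specified by a list of allowed transitions between letters. A word is \emph{admissible} if it occurs in $\Sigma$, and \emph{cyclic} if its periodic repetition belongs to $\Sigma$. For $w=w_1\ldots w_n$ we write $A_w=A_{w_n}\cdots A_{w_1}$. The tuple is \emph{uniformly hyperbolic} if there are $c>0$ and $\lambda>1$ such that
\begin{equation}\label{eq:UH}
\|A_w\|\geq c\lambda^{|w|}\quad\mbox{for all admissible } w.
\end{equation}
This is equivalent to the usual definition by a continuous splitting into stable and unstable directions~\cite{Yoccoz}. The property arises in smooth dynamics, in the study of semigroups of M\"obius transformations, and in spectral theory, where it describes the gaps in the spectrum of a Schr\"odinger operator. In control theory it is the planar case of dominance of a switched system~\cite{BJ}.

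The simplest obstruction to (\ref{eq:UH}) is a cyclic word whose product is \emph{elliptic}, i.e., satisfies $|\tr A_w|<2$. Let $\cH$ be the set of uniformly hyperbolic tuples and $\cE$ the set of tuples having such a word. These are disjoint open subsets of $\SL^N$. Their study was initiated by Yoccoz~\cite{Yoccoz}, whose paper includes a theorem of Avila: the complement of $\cH$ is the closure of $\cE$. In particular $\cH\cup\cE$ is dense. Of course, the complement of an open dense set may well have positive measure.

Avila, Bochi, and Yoccoz~\cite{ABY} gave a complete description for the full shift on two letters. In that case a compact set meets only finitely many components of $\cH$, the boundary $\partial\cH$ is the disjoint union of the boundaries of the components, and every tuple outside $\cE$ is in the closure of $\cH$. For general $\Sigma$ they showed that the boundary of each single component is governed by algebraic conditions, and for three matrices they exhibited a heteroclinic connection on such a boundary. They asked how much of the picture for two matrices remains true in general.

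\subsection{Contributions and organization}
Three of the questions in~\cite{ABY} are the following. (i) Is $\partial\cH$ the union of the boundaries of the components of $\cH$? (ii) For an analytic curve $\gamma$ in $\SL^N$, does $\gamma^{-1}(\partial\cH)$ have at most countably many components? (iii) Is every tuple outside $\cE$ in the closure of $\cH$? The third question goes back to~\cite{Yoccoz}. Jacques and Short~\cite{JS} gave a counterexample to it, and Christodoulou~\cite{Chr} showed that it still fails when products equal to the identity are excluded. These examples leave open whether a typical tuple outside $\cE$ is uniformly hyperbolic. We are not aware of an earlier answer to this, or to (i) or (ii). We settle all three problems.

Our tool is the idea of Ahmadi, Jungers, Parrilo, and Roozbehani~\cite{AJPR}: attach Lyapunov functions to the nodes of a labeled graph in which every word can be read, and check one inequality per edge. They used it to bound the joint spectral radius. Section~\ref{sec:graphs} gives a projective version (Theorem~\ref{thm:certificate}). In Section~\ref{sec:winding} we show that if all long products are moderately large, then rotation numbers can be read from a finite De Bruijn graph, and we use this to construct certificates (Theorem~\ref{thm:middle}). Section~\ref{sec:ae} proves that $\cH\cup\cE$ has full measure (Theorem~\ref{thm:ae}) and gives the spectral application (Corollary~\ref{cor:spectrum}). In Section~\ref{sec:three}, certificates with three nodes yield negative answers to (i) and (ii) for every $N\geq3$ (Theorem~\ref{thm:wild}). The same construction shows that the null set $\partial\cH$ can have full Hausdorff dimension. Section~\ref{sec:conclusions} lists some problems that remain open.

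\section{Path-complete graphs and uniform hyperbolicity}\label{sec:graphs}
Let $\PP=\R/\pi\Z$ be the circle of directions in the plane. An \emph{arc} is a closed interval in $\PP$ of length less than $\pi$. We consider directed graphs, finite or infinite, whose edges are labeled by nonempty words of bounded length. The label of a path is the concatenation of the labels of its edges.

\begin{definition}[cf.~\cite{AJPR}]
A labeled graph is \emph{path-complete} for $\Sigma$ if every admissible word is a factor of the label of some path.
\end{definition}

\begin{definition}
A \emph{certificate} for $\cA$ consists of a path-complete graph, a number $\varepsilon>0$, and an arc $I_v$ of length at least $\varepsilon$ for each node $v$, such that the following holds. For each edge from $v$ to $v'$ with label $u$, the arc $A_uI_v$ is contained in the arc obtained from $I_{v'}$ by removing a piece of length $\varepsilon$ at each end.
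\end{definition}

For a finite graph it is enough to check that $A_uI_v\subset\inte I_{v'}$ on every edge.

\begin{theorem}\label{thm:certificate}
A tuple that has a certificate is uniformly hyperbolic.
\end{theorem}

\begin{proof}
For an arc $I=[a,b]$ and a tangent vector $\xi$ at an interior point $x$, let
\[
V_I(x,\xi)=\frac{|\xi|\sin(b-a)}{\sin(x-a)\sin(b-x)}.
\]
This is the Hilbert metric of $I$, and it is preserved by projective maps between arcs. Its density is smallest at the midpoint, where it equals $2\cot(|I|/2)$. On each edge, the Hilbert diameter of $A_uI_v$ in $I_{v'}$ is at most $\Delta=-2\log\sin\varepsilon$. By Birkhoff's theorem~\cite{Birkhoff}, a projective map whose image has diameter at most $\Delta$ contracts the Hilbert metric by the factor $\kappa=\tanh(\Delta/4)<1$. The functions $V_{I_v}$ thus form a graph Lyapunov function that decreases by the factor $\kappa$ along every edge.

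Take a path with $k\geq1$ edges and label $u$, and let $x$ be the midpoint of its first arc. The density at $x$ is at most $2\cot(\varepsilon/2)$. The image of an arc under the last edge has length at most $\pi-2\varepsilon$, so its density is at least $2\tan\varepsilon$. Hence the projective derivative of $A_u$ at $x$ is at most $\kappa^{k-1}\cot(\varepsilon/2)/\tan\varepsilon$. This derivative is at least $\|A_u\|^{-2}$, so $\|A_u\|$ is exponentially large in $k$. The edge labels have bounded length, and every admissible word is obtained from such a label $u$ by deleting boundedly many letters at each end. This gives (\ref{eq:UH}).
\end{proof}

\begin{remark}\label{rmk:converse}
For finite graphs, Theorem~\ref{thm:certificate} is a form of the multicone criterion of~\cite{ABY}; see also the path-complete positivity of~\cite{FJS}. It is shown in~\cite{ABY} that every uniformly hyperbolic tuple has a family of multicones, and their components give a finite certificate. What is new below is the way in which the certificates are found.
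\end{remark}

\section{Winding numbers and De Bruijn graphs}\label{sec:winding}
Fix $\cA$, let $R_\theta$ be the rotation by $\theta$, and consider the family
\[
\cA(\theta)=(R_\theta A_1,\ldots,R_\theta A_N),\qquad \theta\in[0,\pi].
\]
We write $A_w(\theta)$ for its products. For each $i$ choose a continuous path $(A_i^s)_{0\leq s\leq1}$ in $\SL$ from the identity to $A_i$, and let $K$ bound the norms of all the matrices $A_i^s$. The path $R_{s\theta}A_i^s$ determines a lift $F_{i,\theta}:\R\to\R$ of the action of $R_\theta A_i$ on $\PP$. This lift is increasing, commutes with translation by $\pi$, and satisfies $F_{i,\theta}=F_{i,0}+\theta$.

For an integer $L\geq1$ define
\[
\Theta_L=\{\theta\in[0,\pi]:\ \|A_w(\theta)\|\geq2K^2\mbox{ for all admissible $w$ with }|w|\geq L\}.
\]
The threshold $2K^2$ does not depend on $L$. We will show that this weak growth condition implies exponential growth for all but finitely many $\theta$.

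Let $x\in\Sigma$ have period $n$. We interpolate its products by setting $\Phi(0)=I$ and
\[
\Phi(k+s)=R_{s\theta}A_{x_k}^s\Phi(k),\qquad k=0,1,\ldots,\quad 0\leq s\leq1.
\]
Put $g=\Phi(n)$, so that $\Phi(s+n)=\Phi(s)g$. Suppose $\theta\in\Theta_L$. Then no high power of $g$ is close to $\pm I$. Hence $g$ is hyperbolic or parabolic, $\|g^k\|\to\infty$, and $g$ has an eigenvector $v$ whose eigenvalue has modulus at most one. The direction $e(s)$ of $\Phi(s)v$ defines a loop $\R/n\Z\to\PP$. We denote its degree by $d_\theta(x)$.

\begin{lemma}\label{lem:winding}
For every $L$ there is $\eta>0$ such that $d_\theta(x)=d_{\theta'}(x)$ for all periodic $x\in\Sigma$ and all $\theta,\theta'\in\Theta_L$ with $|\theta-\theta'|<\eta$.
\end{lemma}

\begin{proof}
Let $M_\theta(s,\ell)=\Phi(s+\ell)\Phi(s)^{-1}$, which is $n$-periodic in $s$. For real $\ell\geq L$, this matrix is the product of an admissible word of length at least $L$, multiplied on each side by a matrix of norm at most $K$. Matrices in $\SL$ have the same norm as their inverses, so $\|M_\theta(s,\ell)\|\geq2$.

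A matrix $M\in\SL$ of norm greater than one has a most contracted direction $\sigma(M)\in\PP$, which depends continuously on $M$. The loops
\begin{equation}\label{eq:loops}
s\longmapsto\sigma(M_\theta(s,\ell)),\qquad \ell\geq L,
\end{equation}
are therefore all homotopic.

For a unit vector $z$ we have $|\sin\angle(z,\sigma(M))|\leq|Mz|/\|M\|$. The matrix $M_\theta(s,kn)=\Phi(s)g^k\Phi(s)^{-1}$ does not expand the direction $e(s)$, and its norm tends to infinity with $k$, uniformly in $s$. Thus the loop (\ref{eq:loops}) with $\ell=kn$ converges uniformly to $e$. It follows that every loop in (\ref{eq:loops}) has degree $d_\theta(x)$.

Now take $\ell=L$. For $s\in[k,k+1]$, the matrix $M_\theta(s,L)$ is determined by $\theta$, $s-k$, and the word $x_k\ldots x_{k+L}$, that is, by an edge of the De Bruijn graph of dimension $L$. There are finitely many edges, and $\sigma$ is uniformly continuous on the compact set $\{2\leq\|M\|\leq K^{L+2}\}$. Hence there is $\eta>0$, independent of $x$, such that the loops for $\theta$ and $\theta'$ are everywhere within $\pi/4$ of each other when $|\theta-\theta'|<\eta$. They then have the same degree.
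\end{proof}

The homotopy in $\ell$ is borrowed from Hopf's proof of the theorem of turning tangents~\cite{Hopf}. The next step follows a familiar principle, due to Johnson~\cite{Johnson}: a locally constant rotation number signals hyperbolicity.

\begin{theorem}\label{thm:middle}
Let $\eta$ be as in Lemma~\ref{lem:winding}, and let $\theta_-,\theta_+\in\Theta_L$ satisfy $0<\theta_+-\theta_-<\eta$. Then $\cA(\theta)\in\cH$ for all $\theta\in(\theta_-,\theta_+)$. In particular, $\cA(\theta)\in\cH$ for all but finitely many $\theta\in\Theta_L$.
\end{theorem}

\begin{proof}
Let $x\in\Sigma$ have period $n$. Lifting the loops $e$ for $\theta_-$ and $\theta_+$, we obtain real sequences with
\[
a_{k+1}=F_{x_k,\theta_-}(a_k),\qquad b_{k+1}=F_{x_k,\theta_+}(b_k).
\]
We choose the lifts so that $a_0\leq b_0<a_0+\pi$. By Lemma~\ref{lem:winding}, both sequences increase by the same multiple of $\pi$ over a period, so $b_k-a_k$ is $n$-periodic.

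If $b_k\geq a_k$, then $b_{k+1}\geq a_{k+1}+\theta_+-\theta_-$. If $b_k\geq a_k+\pi$ for some $k$, then the same holds for all later $k$, which contradicts periodicity. Hence
\[
\theta_+-\theta_-\leq b_k-a_k<\pi\quad\mbox{for all }k.
\]
For $\theta\in(\theta_-,\theta_+)$ we also have
\[
F_{x_k,\theta}([a_k,b_k])=[\,a_{k+1}+(\theta-\theta_-),\ b_{k+1}-(\theta_+-\theta)\,].
\]
Associate with $x$ a directed cycle with $n$ nodes, arcs $[a_k,b_k]$, and edge labels $x_k$. Since $\Sigma$ is transitive, the disjoint union of these cycles over all periodic $x$ is path-complete. It is a certificate for $\cA(\theta)$ with $\varepsilon=\min\{\theta-\theta_-,\theta_+-\theta\}$, and Theorem~\ref{thm:certificate} applies.

For the last claim, note that an interval of length less than $\eta$ contains at most two points $\theta\in\Theta_L$ with $\cA(\theta)\notin\cH$.
\end{proof}

\section{Almost every tuple is uniformly hyperbolic or elliptic}\label{sec:ae}
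It remains to treat the parameters for which arbitrarily long products have bounded norm. We show that these parameters are surrounded by elliptic ones.

\subsection{Long words with bounded trace}
Write $\Delta_w(\theta)=\tr A_w(\theta)$ for $\theta\in\R$.

\begin{lemma}\label{lem:holes}
Let $\beta\geq2$, let $w$ be a word of length $n\geq8\log\beta$, and suppose that $2\leq|\Delta_w(\theta_0)|\leq\beta$. Then there is $d$ with $0<d\leq\sqrt{(8\log\beta)/n}$ such that $[\theta_0-d,\theta_0+d]$ contains an interval of length $d/(e\beta)$ on which $|\Delta_w|<2$.
\end{lemma}

\begin{proof}
The function $\Delta_w$ is a nonzero homogeneous polynomial of degree $n$ in $\cos\theta$ and $\sin\theta$. As $\theta$ runs over $[0,\pi]$, the translation number of the lift of $A_w(\theta)$ increases continuously by $n\pi$. Whenever it belongs to $\pi/2+\pi\Z$, the matrix is conjugate to a quarter turn and has trace zero. So $\Delta_w$ has $n$ distinct real zeros modulo $\pi$, and
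\[
\Delta_w(\theta)=c\prod_{j=1}^n\sin(\theta-z_j).
\]
Let $h=\log|\Delta_w|$. Between zeros, $h''=-\sum_j\sin^{-2}(\theta-z_j)\leq-n$. By symmetry we may assume $h'(\theta_0)\leq0$. Let $z$ be the first zero to the right of $\theta_0$, and put $\delta=\sqrt{(2\log\beta)/n}\leq1/2$.

If $z-\theta_0>2\delta$, then $h\leq\log\beta-n\delta^2/2=0$ on $[\theta_0+\delta,\theta_0+2\delta]$, and we take $d=2\delta$.

Otherwise take $d=z-\theta_0\leq1$. The function $\psi(\theta)=h(\theta)-\log\sin(z-\theta)$ is concave on $[\theta_0,z)$, and $\psi'(\theta_0)\leq\cot d\leq1/d$. Thus $\psi\leq\psi(\theta_0)+1$ on this interval, and there
\[
|\Delta_w(\theta)|\leq e\beta\,\frac{\sin(z-\theta)}{\sin d}\leq\frac{2e\beta(z-\theta)}{d}.
\]
The right side is less than $2$ when $z-\theta<d/(e\beta)$.
\end{proof}

\subsection{The dichotomy}
We can now prove our first main result.

\begin{theorem}\label{thm:ae}
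Let $\Sigma$ be a transitive subshift of finite type on $N$ letters. For every $\cA\in\SL^N$ and almost every $\theta$, the tuple $\cA(\theta)$ belongs to $\cH\cup\cE$. Consequently $\cH\cup\cE$ has full Haar measure in $\SL^N$, and $\partial\cH$ and $\partial\cE$ have measure zero.
\end{theorem}

\begin{proof}
Let $X$ be the closed set of $\theta\in[0,\pi]$ with $\cA(\theta)\notin\cH\cup\cE$. By Theorem~\ref{thm:middle}, $X\cap\bigcup_L\Theta_L$ is countable.

Let $\theta_0\in X$ lie in no $\Theta_L$. There are arbitrarily long admissible words whose products at $\theta_0$ have norm less than $2K^2$. By transitivity, each of them becomes cyclic after at most $N$ letters are appended. We obtain arbitrarily long cyclic words $w$ with $|\Delta_w(\theta_0)|\leq\beta:=4K^{N+2}$. Since $\cA(\theta_0)\notin\cE$, we also have $|\Delta_w(\theta_0)|\geq2$. Lemma~\ref{lem:holes} now gives arbitrarily small intervals centered at $\theta_0$ in which a proportion at least $1/(2e\beta)$ lies outside $X$. So $\theta_0$ is not a density point of $X$.

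Thus $X$ has at most countably many density points, and it has measure zero by Lebesgue's density theorem. Each map $\cA\mapsto\cA(\theta)$ preserves Haar measure, so Fubini's theorem gives the second claim. Finally, $\partial\cH$ and $\partial\cE$ are disjoint from $\cH\cup\cE$.
\end{proof}

\begin{remark}
One can search in parallel for a finite certificate and for an elliptic cyclic word. Both searches involve only strict inequalities. By Theorem~\ref{thm:ae} and Remark~\ref{rmk:converse}, this procedure terminates, and decides uniform hyperbolicity, for almost every tuple.
\end{remark}

\subsection{An application to Schr\"odinger operators}
Given real numbers $v_1,\ldots,v_N$ and $x\in\Sigma$, let $H_x$ be the operator on $\ell^2(\Z)$ defined by $(H_xu)_k=u_{k+1}+u_{k-1}+v_{x_k}u_k$. Its transfer matrices at energy $E$ are
\[
\begin{bmatrix}E-v_i&-1\\1&0\end{bmatrix}
=\begin{bmatrix}1&E\\0&1\end{bmatrix}\begin{bmatrix}-v_i&-1\\1&0\end{bmatrix}.
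\]
Johnson's theorem~\cite{Johnson} states that, if $x$ has a dense orbit, the spectrum $S$ of $H_x$ is the set of energies at which this tuple is not uniformly hyperbolic. An energy at which a cyclic word is elliptic lies in the spectrum of the corresponding periodic operator, and also in the interior of $S$.

\begin{corollary}\label{cor:spectrum}
Almost every $E\in S$ belongs to the spectrum of $H_y$ for some periodic $y\in\Sigma$, and $\partial S$ has Lebesgue measure zero.
\end{corollary}

\begin{proof}
We have $S\subseteq[-\rho,\rho]$, where $\rho=2+\max_i|v_i|$. We repeat the proof of Theorem~\ref{thm:ae} on this interval, with $\theta=-E$ and with $R_\theta$ replaced by the shear above. The constant $K$ is now taken to bound the sheared paths. Lemma~\ref{lem:winding} is unchanged, and two adjustments are needed elsewhere.

First, $\partial_\theta F_{i,\theta}$ is only nonnegative. It vanishes exactly when the image direction is horizontal, and this cannot happen at two consecutive steps. By compactness, the composition of two lifts has $\theta$-derivative at least some $c>0$. The proof of Theorem~\ref{thm:middle} then gives $c(\theta_+-\theta_-)\leq b_k-a_k<\pi$. It yields a certificate with edges from $k$ to $k+2$, labeled $x_kx_{k+1}$, and with $\varepsilon$ multiplied by $c$.

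Second, the trace of a word of length $n$ is a polynomial of degree $n$ in $E$ whose zeros are real and lie in $[-\rho,\rho]$. In Lemma~\ref{lem:holes} we replace the sine by the identity function and use $h''\leq-n/(4\rho^2)$. The inequality $h'(\theta_0)\leq0$ ensures that there is a zero to the right of $\theta_0$. The same proof applies for large $n$, with $\delta$ multiplied by $2\rho$.
\end{proof}

\section{The boundary for three matrices}\label{sec:three}
In this section $\Sigma$ is the full shift. We call a point of $\partial\cH$ \emph{buried} if it lies in the closure of no component of $\cH$.

The construction lets the attracting point of a strongly hyperbolic matrix $Q$ slide across the Cantor set of stable directions of a pair $(A,B)$. Each point of the Cantor set gives a heteroclinic connection. We select points at which the images of a fixed arc under all powers of $Q$ fall into gaps of the Cantor set. A small displacement then produces a certificate.

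\subsection{A family of triples}
Identify $\PP$ with $\R\cup\{\infty\}$, so that matrices act as M\"obius maps. Fix $\Lambda\in(2,3)$ and an integer $m\geq3$. Let $A,B$ be hyperbolic matrices such that
\begin{itemize}
\item their repelling fixed points are $0$ and $1$, respectively;
\item their attracting fixed points lie outside $[-2,3]$;
\item their derivatives on $[0,1]$ lie strictly between $2$ and $\Lambda$.
\end{itemize}
An example is $A(y)=\lambda y$ and $B(y)=\lambda y-\lambda+1$, with $2<\lambda<\Lambda$. The pairs that take this form after an affine change of coordinate make up an open subset of $\SL^2$.

For a word $v$ in the letters $A,B$, let $f_v$ be the corresponding map, with the first letter applied first, and let $C_v=f_v^{-1}[0,1]$. Then $C_A=[0,c_A]$ and $C_B=[c_B,1]$, where $c_A<1/2<c_B$. Moreover $\Lambda^{-|v|}\leq|C_v|\leq2^{-|v|}$. The inverse branches are smooth contractions of $[0,1]$, so they have bounded distortion: there is $\Gamma\geq1$ such that
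\begin{equation}\label{eq:distortion}
\Gamma^{-1}|I|\leq|f_v^{-1}I|/|C_v|\leq\Gamma|I|
\end{equation}
for all $v$ and all intervals $I\subseteq[0,1]$. An infinite word $w$ determines a point $t(w)\in\bigcap_nC_{w_1\ldots w_n}$.

Let $y_0=\max C_{B^{m-1}A}$. If $w$ does not begin with $B^m$, then $t(w)\leq y_0$. Since $A(1/2)>1$, we can choose numbers with
\[
y_0<y_1<y_1'<\min C_{B^m},\qquad 1<r<y_2<A(1/2).
\]
Set
\[
Y=\PP\setminus(y_1,y_2),\qquad U=[1/2,c_B).
\]

For $t\in[y_1',1]$ and $\mu>1$, let $Q_t$ be the matrix of positive trace that acts as $\zeta\mapsto\zeta/\mu$ in the coordinate $\zeta=(y-t)/(y-r)$. Its attracting point is $t$, its repelling point is $r$, and it depends analytically on $t$. On $Y$, the coordinate $\zeta$ lies between two positive constants that do not depend on $t$. Also $t-y=\zeta(r-t)/(1-\zeta)$. Hence there is $\alpha>1$, independent of $t$ and $\mu$, such that for all large $\mu$,
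\begin{equation}\label{eq:images}
Q_t^j(Y)\subseteq[\,t-\alpha\mu^{-j},\ t-\mu^{-j}/\alpha\,],\qquad j\geq1.
\end{equation}
Put $D=3\alpha\Gamma^2\Lambda/|U|$. From now on $\mu$ is large enough that (\ref{eq:images}) holds and $D/\mu<\Lambda^{-m}$.

We define a set $\mathcal W$ of infinite words one letter at a time. Each word begins with $B^m$. For $i\geq m$, let $\ell_i=|C_{w_1\ldots w_i}|$. The letter $w_{i+1}$ is required to be $A$ if $m$ divides $i$, or if
\begin{equation}\label{eq:window}
\mu^{-j}/D\leq\ell_i\leq D\mu^{-j}\quad\mbox{for some }j\geq1.
\end{equation}
Otherwise it is free. Note that $B^m$ occurs in such a word only at the beginning.

\begin{lemma}\label{lem:gaps}
Let $w\in\mathcal W$ and $t=t(w)$. For each $j\geq1$ there is a prefix $v_j$ of $w$ such that
\[
P_j:=[\,t-3\alpha\mu^{-j},\ t-\mu^{-j}/\alpha\,]\subset f_{v_j}^{-1}(U).
\]
\end{lemma}

\begin{proof}
Let $i$ be the first index with $\ell_i\leq D\mu^{-j}$, and $i'$ the first with $\ell_{i'}<\mu^{-j}/D$. Then $i>m$, and (\ref{eq:distortion}) gives $\ell_i\geq D\mu^{-j}/(\Gamma\Lambda)$. In particular $i'>i$. By (\ref{eq:window}), the letters $w_{i+1},\ldots,w_{i'}$ are all equal to $A$. So $C_{w_1\ldots w_i}$ and $C_{w_1\ldots w_{i'}}$ have the same left endpoint $p$, and
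\[
0\leq t-p<\mu^{-j}/D<\mu^{-j}/\alpha.
\]
Write $w_1\ldots w_i=v_jBA^q$ with $q\geq0$. Then $p=f_{v_j}^{-1}(c_B)$. Hence $f_{v_j}^{-1}(U)$ is a half-open interval with right endpoint $p$. By (\ref{eq:distortion}), its length is at least $|U|\ell_i/\Gamma\geq3\alpha\mu^{-j}$. It therefore contains $P_j$.
\end{proof}

\subsection{Certificates with three nodes}
Each selected parameter is a limit, from the left, of uniformly hyperbolic ones.

\begin{proposition}\label{prop:approx}
Let $w\in\mathcal W$, $t=t(w)$, and $t_n=t-\alpha\mu^{-n}$. Then $(A,B,Q_{t_n})\in\cH$ for all large $n$.
\end{proposition}

\begin{proof}
Take $n$ so large that $t_n\geq y_1'$, and write $Q=Q_{t_n}$ and $Z=P_n$. By (\ref{eq:images}),
\[
Q^j(Y)\subset\inte P_j,\qquad 1\leq j\leq n.
\]
The arc $Z$ contains $t_n$ in its interior and does not contain $r$, so $Q(Z)\subset\inte Z$.

We next follow $P_j$ under $A$ and $B$. Let $u$ be a nonempty prefix of $v_j$. Both $P_j$ and $t$ lie in $C_u$, and $P_j$ is to the left of $t$. The word that determines $f_u(t)$ does not begin with $B^m$. Therefore
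\begin{equation}\label{eq:follow}
f_u(P_j)\subseteq[0,y_0]\subset\inte Y.
\end{equation}

Call $u$ an \emph{exit word} for $j$ if it is not a prefix of $v_j$ but becomes one when its last letter is deleted. If that letter is $A$, it acts on a subset of $C_B$ or of $U$, so $f_u(P_j)\subseteq[A(1/2),A(1)]\subset(y_2,3)$. If it is $B$, it acts on a subset of $C_A$ or of $U$, so $f_u(P_j)$ is a compact subset of $(-2,0)$. There are finitely many exit words with $j\leq n$. For small $\eta>0$, the arc $J=\PP\setminus(-\eta,y_2)$ thus satisfies
\begin{equation}\label{eq:exit}
f_u(P_j)\subset\inte J\subset\inte Y
\end{equation}
for all of them. The arc $J$ contains the attracting points of $A$ and $B$ in its interior and avoids their repelling points. Both matrices therefore map $J$ into $\inte J$.

Consider the graph with nodes $Y,Z,J$ and the following edges.
\begin{itemize}
\item $J\to J$ and $J\to Y$, each with the labels $A$ and $B$.
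\item $Y\to Z$ with label $Q^n$, and $Z\to Z$ with label $Q$.
\item For $1\leq j<n$: $Y\to Y$ with label $Q^ju$, where $u$ is a nonempty prefix of $v_j$ or an exit word for $j$; and $Y\to J$ with label $Q^ju$, where $u$ is an exit word for $j$.
\item $Z\to Y$ with label $u$, where $u$ is a nonempty prefix of $v_n$ or an exit word for $n$; and $Z\to J$ with label $u$, where $u$ is an exit word for $n$.
\end{itemize}
By the inclusions above, each edge maps its initial arc into the interior of its terminal arc.

Every block $Q^jv$, with $j\geq1$ and $v$ a nonempty word in $A,B$, labels a path from $Y$ to $Y$. Indeed, $v$ either is a prefix of $v_{\min\{j,n\}}$ or begins with an exit word, and in the latter case any remaining letters are read from $J$. For any word $u$ in the three letters, $QuA$ is a concatenation of such blocks. The graph is thus path-complete, and Theorem~\ref{thm:certificate} applies.
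\end{proof}

\subsection{Buried points}
We use the following standard properties of a uniformly hyperbolic tuple over the full shift~\cite{ABY}. Every product is hyperbolic. Each forward sequence of letters has a stable direction, which depends continuously on the sequence, and each backward sequence has an unstable direction. No stable direction equals an unstable direction. The attracting point of a matrix of the tuple is an unstable direction. If $s$ is the repelling point of the matrix with letter $i$, then $A_v^{-1}s$ is the stable direction of the sequence $viii\ldots$

\begin{proposition}\label{prop:buried}
If $w\in\mathcal W$ contains infinitely many letters $B$, then $(A,B,Q_{t(w)})$ is a buried point of $\partial\cH$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:approx}, the triple is in the closure of $\cH$. It suffices to show that it is in the closure of no component, as this also shows that it is not in $\cH$.

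For any triple of hyperbolic matrices, let $u$ and $u'$ be the attracting points of the third and first matrices. Let $p_n$ and $q_n$ be the preimages, under the product with word $w_1\ldots w_n$, of the repelling points of the first and second matrices. These four points depend continuously on the triple. At our triple, $p_n$ and $q_n$ are the endpoints of $C_{w_1\ldots w_n}$. The point $u=t(w)$ lies strictly between them, since both letters occur infinitely often in $w$, while $u'\notin[0,1]$. Thus $\{p_n,q_n\}$ separates $u$ from $u'$ on the circle.

Suppose that our triple is in the closure of a component $\cH_0$. Separation is an open condition, so for each $n$ it holds at some point of $\cH_0$. On $\cH_0$, the stable directions $p_n,q_n$ never meet the unstable directions $u,u'$. By connectedness, separation holds throughout $\cH_0$, for every $n$.

Now fix a triple in $\cH_0$. As $n\to\infty$, both $p_n$ and $q_n$ converge to the stable direction of $w$, which differs from $u$ and $u'$. They cannot separate $u$ from $u'$ for large $n$, a contradiction.
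\end{proof}

\begin{theorem}\label{thm:wild}
Consider the full shift on $N\geq3$ letters.
\begin{itemize}
\item[(a)] The set $\partial\cH$ has buried points.
\item[(b)] There is an analytic curve $\gamma$ in $\SL^N$ such that $\gamma^{-1}(\partial\cH)$ has uncountably many components.
\item[(c)] For $N=3$, the buried points form a set of Hausdorff dimension $9=\dim\SL^3$.
\end{itemize}
\end{theorem}

\begin{proof}
First let $N=3$, and let $T$ be the set of points $t(w)$ covered by Proposition~\ref{prop:buried}. We estimate its dimension.

By (\ref{eq:distortion}), $\ell_{i+q}\leq\Gamma2^{-q}\ell_i$. So for each $j$, at most $1+\log_2(\Gamma D^2)$ indices $i$ satisfy (\ref{eq:window}). Since $\ell_n\geq\Lambda^{-n}$, at most $(n\log\Lambda+\log D)/\log\mu$ values of $j$ arise among the indices $i\leq n$. The constant $D$ does not depend on $\mu$. For all large $\mu$, at most $2n/m+O(1)$ of the first $n$ letters are therefore prescribed, uniformly over $\mathcal W$.

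Choose the free letters by independent tosses of a fair coin. The law of $t(w)$ is carried by $T$, and it gives mass $O(2^{-(1-2/m)n})$ to each interval $C_v$ with $|v|=n$. Distinct such intervals are at distance at least $(c_B-c_A)\Lambda^{-n}$ from each other. The mass distribution principle gives
\begin{equation}\label{eq:dim}
\dim_{\rm H}T\geq d:=\Bigl(1-\frac2m\Bigr)\frac{\log2}{\log\Lambda}>0.
\end{equation}
In particular $T$ is uncountable, which proves (a).

Let $\gamma(t)=(A,B,Q_t)$ for $t\in[y_1',1]$. Then $T\subseteq\gamma^{-1}(\partial\cH)$. By Proposition~\ref{prop:approx}, any two points of $T$ are separated by a point of $\gamma^{-1}(\cH)$. They thus lie in different components of $\gamma^{-1}(\partial\cH)$, which proves (b).

For $N>3$, append $N-3$ copies of $A$ to each triple. This does not affect uniform hyperbolicity, and the proof of Proposition~\ref{prop:buried} uses only the first three matrices. So (a) and (b) follow as before.

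For (c), note that $(A,B,r,\mu,t)$ are smooth local coordinates on $\SL^3$, where $r$ and $t$ are read in the affine coordinate normalized by $(A,B)$. The bound (\ref{eq:dim}) holds for every $(A,B,r)$ in a nonempty open set and all sufficiently large $\mu$. It therefore holds on a set of parameters $(A,B,r,\mu)$ of positive outer Lebesgue measure in $\R^8$. By the slicing inequality~\cite[Theorem~7.7]{Mattila}, a subset of $\R^8\times\R$ whose fibers have dimension at least $d$ over such a set has dimension at least $8+d$. Letting $m\to\infty$ and $\Lambda\to2$ proves (c).
\end{proof}

By the description of pairs in~\cite{ABY}, the bound $N\geq3$ in Theorem~\ref{thm:wild} is optimal. Part (c) shows that Theorem~\ref{thm:ae} cannot be improved to a bound on the Hausdorff dimension of the exceptional set.

\section{Conclusions and future directions}\label{sec:conclusions}
Path-complete graphs gave us two kinds of certificates of uniform hyperbolicity. Infinite graphs made of all periodic orbits showed that the boundary of the hyperbolicity locus always has measure zero. Graphs with three nodes and long edge labels showed that, from three matrices on, this boundary is not the union of the boundaries of the components. For three matrices, the remaining points have full dimension.

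A further question in~\cite{ABY} asks whether the boundaries of distinct components are always disjoint. Our arguments do not decide it. We also do not know whether uniform hyperbolicity is decidable for every rational tuple; the related mortality problem for $2\times2$ integer matrices was recently shown to be undecidable~\cite{QSDL}. The curve in Theorem~\ref{thm:wild} is not a family of Schr\"odinger transfer matrices. Can the spectrum in Corollary~\ref{cor:spectrum} have uncountably many components? Finally, the winding numbers of Section~\ref{sec:winding} are specific to the plane, and it would be interesting to find a substitute for dominated splittings in higher dimension.

\end{document}
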